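# Symmetry of L¹(G) and the Lᵖ functional calculus of Laplacians on solvable Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study which solvable Lie groups have Laplacians with a differentiable $L^p$ functional calculus. We prove that *every* sub-Laplacian has one on a large class of groups of exponential growth, including all simply connected metabelian groups and all Heintze groups. For exponential groups, we show that symmetry of $L^1(G)$ is necessary for this property but not sufficient: one five-dimensional group carries a Laplacian that is neither of differentiable nor of holomorphic type. We also settle the Ludwig–Müller conjecture on holomorphic $L^p$-type. One implication is true and the other is false.

## 1. Introduction

Let $G$ be a simply connected solvable Lie group with Lie algebra $\mathfrak g$ and right Haar measure $dg$. It is *exponential* if no $\operatorname{ad}X$ has a nonzero purely imaginary eigenvalue. A *sub-Laplacian* is an operator $L=-\sum X_j^2$, where the left-invariant fields $X_j$ generate $\mathfrak g$. It is a *Laplacian* if they form a basis.

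We say that $L$ has a *differentiable $L^p$ calculus* if, for some $k$,
$$\|F(L)\|_{p\to p}\le C\|F\|_{(k)},\qquad \|F\|_{(k)}=\max_{j\le k}\ \sup_{\lambda\ge0}\,(1+\lambda)^k|F^{(j)}(\lambda)| .$$
Any Mihlin–Hörmander theorem implies this estimate. We say that $L$ is of *holomorphic $L^p$-type* if every $F\in C_0[0,\infty)$ with $F(L)$ bounded on $L^p$ extends holomorphically to a fixed neighbourhood of some point of the $L^2$-spectrum $[0,\infty)$.

Akylzhanov, Kuznetsova, Ruzhansky and Zhang [1] recall the open problem of determining which groups behave like the $ax+b$ groups, where the calculus is differentiable. Following Christ and Müller [4], they suggest that the criterion might be *symmetry* of $L^1(G)$, meaning that self-adjoint elements have real spectrum.

### Known results

A differentiable calculus exists on all groups of polynomial growth (Alexopoulos [2]). In exponential growth it is known for a distinguished Laplacian on Iwasawa $AN$ groups (Hebisch [8]; Cowling, Giulini, Hulanicki and Mauceri [6]). It is also known for sub-Laplacians adapted to certain semidirect product decompositions (Hebisch [9], Mustapha [16], Gnewuch [7]), in some cases with precise Mihlin–Hörmander theorems [11, 14, 15].

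The first solvable example of holomorphic type is in [4]. Holomorphic type can occur only when $L^1(G)$ is not symmetric [10, 13].

For $\ell\in\mathfrak g^*$ put
$$\mathfrak g(\ell)=\{X:\ell([X,\mathfrak g])=0\},\qquad \mathfrak m=\mathfrak g(\ell)+[\mathfrak g,\mathfrak g],$$
and let $\mathfrak m^\infty$ be the smallest ideal of $\mathfrak m$ with nilpotent quotient. The coadjoint orbit of $\ell$ is a *Boidol orbit* if $\ell(\mathfrak m^\infty)\neq0$. For exponential $G$ the position was as follows.

* $L^1(G)$ is symmetric if and only if there is no Boidol orbit (Poguntke [17]).
* If some Boidol orbit has closed restriction to the nilradical, every sub-Laplacian is of holomorphic $L^p$-type for $p\ne2$ (Hebisch, Ludwig and Müller [10]).
* **Conjecture** (Ludwig and Müller [13], as stated in [10]). $G$ carries a sub-Laplacian of holomorphic $L^p$-type if and only if it has a closed Boidol orbit.

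### New results

Fix a Cartan subalgebra $\mathfrak h$. Grouping its generalized root spaces by the real part of the root gives
$$\mathfrak g=\bigoplus_{\alpha\in\mathfrak h^*}\mathfrak g_\alpha,\qquad [\mathfrak g_\alpha,\mathfrak g_\beta]\subset\mathfrak g_{\alpha+\beta}.$$
Call $\alpha$ a *weight* if $\mathfrak g_\alpha\ne0$. Consider the following condition.

> $(*)$  $[\mathfrak g_\alpha,\mathfrak g_\beta]=0$ whenever $\alpha,\beta$ are nonzero weights that are not positive multiples of each other.

**Theorem A.** *If $G$ satisfies $(*)$, every sub-Laplacian on $G$ has a differentiable $L^p$ calculus for $1\le p\le\infty$.*

Condition $(*)$ holds for all metabelian groups, since $\mathfrak g_\alpha\subset[\mathfrak g,\mathfrak g]$ for $\alpha\ne0$. It holds for all Heintze groups $N\rtimes\mathbb R$, where $\mathbb R$ contracts $N$, and it is preserved by direct products. No compatibility between $L$ and the group structure is assumed.

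**Theorem B.** *Let $G$ be exponential with a Boidol orbit $\Omega$. There is a Laplacian $L$ on $G$ such that, for every $p\in[1,\infty)\setminus\{2\}$:*

*(a) $L$ has no differentiable $L^p$ calculus. In fact $F(L)$ is unbounded on $L^p$ for some Schwartz function $F$.*

*(b) If $0\notin\overline\Omega$, then $L$ is of holomorphic $L^p$-type.*

**Theorem C.** *Let $\mathfrak g$ have basis $T,W,X,Y,Z$ and nonzero brackets*
$$[T,X]=X,\qquad [T,Y]=-Y,\qquad [X,Y]=[T,W]=Z.$$
*Let $L=-(T^2+W^2+X^2+Y^2+Z^2)$. Then $L^1(G)$ is symmetric, so $L$ is not of holomorphic type. Nevertheless, for every $p\in[1,\infty)\setminus\{2\}$ and $\sigma>1$, there is a compactly supported $F$ on $[0,\infty)$ of Gevrey class $\sigma$ such that $F(L)$ is unbounded on $L^p$.*

**Corollary 1.** *The "if" part of the Ludwig–Müller conjecture is true. The "only if" part is false: for $n\ge4$, the Iwasawa group $AN$ of $SL_n(\mathbb R)$ has no closed Boidol orbit, but carries a Laplacian of holomorphic $L^p$-type for all $p\in[1,\infty)\setminus\{2\}$.*

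By [6], the same group carries a Laplacian with a differentiable calculus. So the type depends on the Laplacian, not only on the group.

**Corollary 2.** *Let $G$ be exponential and $p\in[1,\infty)\setminus\{2\}$. Then $L^1(G)$ is symmetric if and only if no sub-Laplacian on $G\times\mathbb R$ is of holomorphic $L^p$-type.*

**Corollary 3.** *Let $G$ be exponential. Suppose that $\mathfrak h$ acts semisimply and that no nonzero weight is a negative multiple of another, as holds for Iwasawa groups. The following are equivalent:*

1. *$L^1(G)$ is symmetric.*
2. *$(*)$ holds.*
3. *Every sub-Laplacian has a differentiable $L^1$ calculus.*
4. *Every Laplacian has a differentiable $L^p$ calculus for some $p\in[1,\infty)\setminus\{2\}$.*

Two questions remain open here. Outside the class of Corollary 3, we do not characterize the groups with property 3. We also do not decide whether the hypothesis $0\notin\overline\Omega$ can be removed from Theorem B(b).

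## 2. Proof of Theorem A

### 2.1. Structure of the group

Let $\mathbb R_+\alpha_1,\dots,\mathbb R_+\alpha_k$ be the distinct rays containing nonzero weights, and put $\mathfrak n_j=\bigoplus_{c>0}\mathfrak g_{c\alpha_j}$. By $(*)$ these are pairwise commuting nilpotent ideals. Hence
$$G=N\rtimes H,\qquad N=N_1\times\dots\times N_k,\qquad \operatorname{Lie}H=\mathfrak g_0.$$

The characters given by Lie's theorem for $\operatorname{ad}$ are determined by their restrictions to $\mathfrak h$, because $\mathfrak g=\mathfrak h+[\mathfrak g,\mathfrak g]$. So each weight $\alpha$ extends to a real character of $\mathfrak g$, and for $X\in\mathfrak g_0$ all eigenvalues of $\operatorname{ad}X$ on $\mathfrak g_\alpha$ have real part $\alpha(X)$. In particular $H$ has polynomial growth, by the Guivarc'h–Jenkins criterion, and is unimodular. In coordinates $g=xh$ we have $dg=dx\,dh$.

Let $a=(a_1,\dots,a_k):H\to\mathbb R^k$ be the homomorphism with $da_j=\alpha_j$. For $r\in\mathbb R^k$, let $\operatorname{dil}_r$ be the automorphism of $N$ acting by $e^{cr_j}$ on $\mathfrak g_{c\alpha_j}$. With $|h|$ a word length on $H$,
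$$\operatorname{Ad}(h)|_{\mathfrak n}=\operatorname{dil}_{a(h)}U(h),\qquad \|U(h)^{\pm1}\|\le C(1+|h|)^{\dim N}.\tag{1}$$
Indeed, $U$ is a representation by triangular complex matrices whose diagonal entries have modulus one. A product of $n$ such matrices from a bounded set has norm $O(n^{\dim N})$.

### 2.2. Convolution powers

Write $u*\mu(g)=\int u(gy^{-1})\,d\mu(y)$.

**Proposition 4.** *There are $m,\kappa$, depending only on $G$, with the following property. Let $f_0,f\in C_c^m(G)$ and $\mu=c\delta_e+f\,dg$. If $u\mapsto u*\mu$ is a contraction on $L^2(G)$, then*
$$\|f_0*\mu^{*n}\|_1\le Cn^\kappa\qquad(n\ge1).$$
*The constant $C$ depends only on $G$, a compact set containing the supports, and bounds for $|c|$ and the $C^m$ norms.*

*Proof.* Write $\operatorname{poly}(n)$ for any bound of this form.

**Step 1: splitting the paths.** The measure $f_0*\mu^{*n}$ is the image of $f_0\,dg\otimes\mu^{\otimes n}$ under $(g_0,\dots,g_n)\mapsto g_0\cdots g_n$. Write $g_i=x_ih_i'$, $h_i=h_0'\cdots h_i'$ and $h_{-1}=e$. Then
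$$g_0\cdots g_n=\Big(\prod_{i=0}^n h_{i-1}x_ih_{i-1}^{-1}\Big)h_n.$$

For each $j$, let $r_j=\lfloor\max_{0\le i\le n}a_j(h_i)\rfloor$, and let $t_j$ be the first $i\ge0$ with $a_j(h_i)\ge r_j$. The pair $(r,t)$ takes $O(n^{2k})$ values, so it suffices to treat the paths with one fixed $(r,t)$.

These paths are described by conditions $h_i\in E_i$ for $0\le i\le n$. Here $E_i$ is the set of $h$ with $|h|\le Cn$ such that, for every $j$,
$$a_j(h)<r_j\ \text{ if }i<t_j,\qquad r_j\le a_j(h)<r_j+1\ \text{ if }i=t_j,\qquad a_j(h)<r_j+1\ \text{ if }i>t_j.$$
Put $E_{-1}=\{e\}$ and $\theta_h(x)=\operatorname{dil}_{-r}(hxh^{-1})$. Suppose that $h\in E_{i-1}$, $h'\in E_i$, and $h^{-1}h'$ lies in the projection of the supports to $H$. Then $a_j(h)\le r_j+C$ for all $j$, and $a_j(h)\ge r_j-C$ if $i=t_j$. By (1),
$$\|d\theta_h\|\le\operatorname{poly}(n),\qquad \|d\theta_h^{-1}|_{\mathfrak n_j}\|\le\operatorname{poly}(n)\quad\text{if }i=t_j.\tag{2}$$

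Push the contribution of our paths forward by $(x,h)\mapsto(\operatorname{dil}_{-r}x,h)$, and call its density $K$. This preserves the $L^1$ norm. A path now ends at $(\xi_0\cdots\xi_n,h_n)$, where $\xi_i=\theta_{h_{i-1}}(x_i)$. By (2), the nilpotency of $N$ and the polynomial growth of $H$, the support of $K$ has measure at most $\operatorname{poly}(n)$. It therefore suffices to prove $\|K\|_2\le\operatorname{poly}(n)$.

**Step 2: factoring into contractions.** Define measures on $N$ by
$$\sigma_0(h')=1_{E_0}(h')\,(\theta_e)_*\big(f_0(xh')\,dx\big),$$
$$\sigma_i(h,h')=1_{E_{i-1}}(h)1_{E_i}(h')\,(\theta_h)_*\big(f(xh^{-1}h')\,dx\big)\qquad(i\ge1).$$
For the rest of the proof, convolution is in the $N$ variable. For $b\in L^2(N)$ and $u\in L^2(N\times H)$ put
$$S_0b(\cdot,h')=b*\sigma_0(h'),$$
$$S_iu(\cdot,h')=c\,1_{E_{i-1}\cap E_i}(h')\,u(\cdot,h')+\int_H u(\cdot,h)*\sigma_i(h,h')\,dh.$$
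Then $b*K=S_n\cdots S_0b$.

For $i\ge1$, the dilation makes $S_i$ unitarily equivalent to right convolution by $\mu$ on $G$, preceded and followed by multiplication by indicator functions. Hence $\|S_i\|\le1$.

**Step 3: moving derivatives to the times $t_j$.** Regard elements of the enveloping algebra $\mathcal U(\mathfrak n)$ as distributions supported at $e$. Put $d_0=2\dim N$ and $m=kd_0$. We claim that, for each fixed $D$ of order at most $d_0$,
$$\|b*D*K\|_2\le\operatorname{poly}(n)\|b\|_2.\tag{3}$$

We may assume $D=D_1*\dots*D_k$, with $D_j$ in the finite-dimensional space $\mathcal U_j$ of elements of $\mathcal U(\mathfrak n_j)$ of order at most $d_0$. For $\xi\in N$,
$$D_j*\delta_\xi=\delta_\xi*\big((I+M_j(\xi))D_j\big),\qquad I+M_j(\xi)=\operatorname{Ad}(\xi^{-1})|_{\mathcal U_j}.$$
In a suitable fixed basis, $M_j(\xi)$ is strictly triangular with entries polynomial in $\log\xi$.

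In $D*\delta_{\xi_0}*\dots*\delta_{\xi_n}$, move each $D_j$ to the position just before $\delta_{\xi_{t_j}}$. This is possible because different $\mathcal U_j$ commute. The element $D_j$ becomes
$$(I+M_j(\xi_{t_j-1}))\cdots(I+M_j(\xi_0))D_j.$$
On expanding, every term with at least $\dim\mathcal U_j$ factors $M_j$ vanishes. We obtain a sum of $\operatorname{poly}(n)$ terms of the form
$$\big(p_0(\xi_0)D^{(0)}*\delta_{\xi_0}\big)*\dots*\big(p_n(\xi_n)D^{(n)}*\delta_{\xi_n}\big).$$
The polynomials $p_i$ belong to a fixed finite set. Each $D^{(i)}$ is a product of basis elements, one from each $\mathcal U_j$ with $t_j=i$. In each term, $(p_i,D^{(i)})=(1,\delta_e)$ except for a number of indices bounded independently of $n$.

Integrating over the paths expresses $b*D*K$ as a sum of $\operatorname{poly}(n)$ terms $S_n'\cdots S_0'b$. Here $S_i'$ is obtained from $S_i$ by replacing $\sigma_i$ with $D^{(i)}*(p_i\sigma_i)$ and $c$ with $cp_i(e)$. No derivative falls on the term containing $c$, because $E_{i-1}\cap E_i=\emptyset$ when $i=t_j\ge1$.

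When $\sigma_i(h,h')\neq0$, the total variation of $D^{(i)}*(p_i\sigma_i(h,h'))$ equals
$$\big\|(\theta_h^{-1}D^{(i)})*\big((p_i\circ\theta_h)\,f(\,\cdot\,h^{-1}h')\big)\big\|_{L^1(N)}.$$
By (2) this is at most $\operatorname{poly}(n)$. The same holds for $i=0$. Since $h^{-1}h'$ stays in a compact set, Young's inequality gives $\|S_i'\|\le\operatorname{poly}(n)$. All but boundedly many factors are unchanged contractions, so (3) follows.

**Step 4: conclusion.** A local parametrix of a left-invariant elliptic operator of order $d_0$ on $N$ gives $\delta_e=b_1*D+b_2$, with $b_1,b_2\in L^2(N)$ compactly supported. Thus $K=b_1*D*K+b_2*K$, and (3) gives $\|K\|_2\le\operatorname{poly}(n)$. ∎

### 2.3. From powers to multipliers

Let $w\ge0$ be a nonzero even Schwartz function with compactly supported Fourier transform. For a large integer $M$ put $\psi=w*(1+s^2)^{-M-1}$. Then $\psi$ is even, has bounded derivatives and compact Fourier support, and satisfies $\psi(s)\asymp(1+s^2)^{-M-1}$. Define
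$$\varphi(\lambda)=c\int_\lambda^\infty\psi(\sqrt t)\,dt,\qquad\varphi(0)=1.$$
This is a diffeomorphism $[0,\infty)\to(0,1]$, with $\varphi\asymp(1+\lambda)^{-M}$ and $-\varphi'\asymp(1+\lambda)^{-M-1}$.

The function $\varphi(s^2)$ has derivative $-2cs\psi(s)$, so it has compact Fourier support. By finite propagation speed, $A=\varphi(L)$ is convolution by a compactly supported kernel. By the local subelliptic estimates for $L$, this kernel is $C^m$ once $M$ is large.

For $|x|\le2$, the operator $B_x=I-(A-x)^2/9$ is an $L^2$ contraction. Proposition 4 gives $\|AB_x^n\|_{1\to1}\le C(1+n)^\kappa$, uniformly in $x$. For $z=x+iy$ with $0<|y|\le1$,
$$A(A-z)^{-1}=(A-\bar z)\sum_{n\ge0}\frac{9^n}{(9+y^2)^{n+1}}\,AB_x^n.$$
Hence $\|A(A-z)^{-1}\|_{1\to1}\le C|y|^{-2\kappa-2}$. The Dynkin–Helffer–Sjöstrand formula now gives, for some $k'$,
$$\|A\Phi(A)\|_{1\to1}\le C\|\Phi\|_{C^{k'}},\qquad\Phi\in C_c^{k'}(-2,2).$$

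Given $F$, set $\Phi(t)=F(\varphi^{-1}(t))/t$ on $(0,1]$. Each derivative of $\varphi^{-1}$ is bounded by a power of $1/t$, and $1+\varphi^{-1}(t)\asymp t^{-1/M}$. So for $k''$ large, $\Phi$ extends to an element of $C_c^{k'}(-2,2)$ of norm at most $C\|F\|_{(k'')}$. Since $F(L)=A\Phi(A)$, this proves the case $p=1$. Duality and interpolation give the other cases. ∎

## 3. Tools for the negative results

From now on $1\le p<\infty$ and $p\ne2$.

Let $\pi$ be a unitary representation of $G$ on $L^2(\mathcal M;\mathcal H)$, where $\mathcal H$ is a Hilbert space. Let $\chi:G\to(0,\infty)$ be a character. Call $(\pi,\chi)$ a *scaling pair* if $\chi^{1/2-1/q}\pi$ defines a strongly continuous isometric representation on $L^q(\mathcal M;\mathcal H)$ for all $1<q<\infty$. Put
$$\pi_\tau=\chi^{i\tau}\pi,\qquad A_\tau=d\pi_\tau(L),\qquad Q_\tau(u)=\sum_j\|d\pi_\tau(X_j)u\|^2.$$
For real $\tau$, the operator $A_\tau$ is the nonnegative self-adjoint operator with form $Q_\tau$. Write $\mathcal N(u)=\max(\|u\|_{4/3},\|u\|_4)$.

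The first lemma is a form of the method of analytic families of representations from [4, 10].

**Lemma 5.** *Let $(\pi,\chi)$ be a scaling pair and $\mathcal N(u)<\infty$. Suppose that $F\in C_0[0,\infty)$ and $F(L)$ is bounded on $L^p$. Then $\Phi(\tau)=\langle F(A_\tau)u,u\rangle$ extends holomorphically to the strip $|\operatorname{Im}z|<\delta:=\min(\frac14,|\frac1p-\frac12|)$, and there*
$$|\Phi(z)|\le\|F(L)\|_{p\to p}\,\mathcal N(u)^2.$$

*Proof.* The operator $K=F(L)$ is its own transpose. So $\|K\|_{q\to q}\le\|K\|_{p\to p}$ for $|1/q-1/2|<\delta$.

Let $\rho$ be the right regular representation. The heat kernels are integrable, so by Stone–Weierstrass $K$ lies in the norm closure of $\rho(C_c(G))$ in $\mathcal B(L^2)$. By amenability, each $\pi_\tau$ extends to this $C^*$-algebra, and it sends $K$ to $F(A_\tau)$.

Choose an approximate identity of probability densities $a_n\in C_c(G)$. Each $K\rho(a_n)$ has a locally integrable convolution kernel. Choose compact right Følner sets $E_n$, and consider the averaging maps
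$$B\longmapsto\frac1{|E_n|}\int_G1_{y^{-1}E_n}\,B\,1_{y^{-1}E_n}\,dy.$$
By Hölder's inequality they are contractions on each $\mathcal B(L^q)$. They multiply convolution kernels by the compactly supported functions $|E_n\cap E_ng|/|E_n|$, which tend to $1$ locally uniformly. Applying them to $K\rho(a_n)$ gives compactly supported $k_n\in L^1(G)$ with
$$\|\rho(k_n)-K\|_{2\to2}\to0,\qquad\|\rho(k_n)\|_{q\to q}\le\|K\|_{q\to q}.$$

The functions $\Phi_n(z)=\int k_n(g)\chi(g)^{iz}\langle\pi(g)u,u\rangle\,dg$ are entire and converge to $\Phi$ on $\mathbb R$. If $\operatorname{Im}z=1/q-1/2$, then $\chi^{iz}\pi$ is isometric on $L^q(\mathcal M;\mathcal H)$, which embeds isometrically in a scalar $L^q$ space. The Coifman–Weiss transference theorem [5] gives
$$|\Phi_n(z)|\le\|\rho(k_n)\|_{q\to q}\|u\|_q\|u\|_{q'}.$$
Vitali's theorem completes the proof. ∎

We also use the two-constants theorem. If $\mathcal D$ is a strip or disc, $I\subset\mathcal D$ is a nondegenerate compact interval, and $\Phi$ is bounded and holomorphic on $\mathcal D$, then
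$$|\Phi(z)|\le\big(\sup_I|\Phi|\big)^{\theta(z)}\big(\sup_{\mathcal D}|\Phi|\big)^{1-\theta(z)}.\tag{4}$$
Here $\theta:\mathcal D\to(0,1]$ is continuous, independent of $\Phi$, and equal to $1$ on $I$. The inequality persists if $\theta$ is decreased.

The last tool is an Agmon estimate for spectral projections.

**Lemma 6.** *Let $A\ge0$ be self-adjoint and let $w$ be bounded and self-adjoint. Suppose that $\eta>0$, $B\ge0$ and*
$$\operatorname{Re}\langle Au,w^2u\rangle\ge(E+\eta)\|wu\|^2-B\|u\|^2\qquad(u\in\operatorname{Dom}A).$$
*Then $\Pi=1_{[0,E]}(A)$ satisfies $\|\Pi w\|^2=\|w\Pi\|^2\le B/\eta$.*

*Proof.* We may assume $\beta=\|w\Pi\|^2>0$. Choose unit vectors $u_n\in\operatorname{ran}\Pi$ with $\Pi w^2u_n-\beta u_n\to0$. Then $\|wu_n\|^2\to\beta$. Since $A$ is bounded on $\operatorname{ran}\Pi$,
$$\operatorname{Re}\langle Au_n,w^2u_n\rangle=\beta\langle Au_n,u_n\rangle+o(1)\le\beta E+o(1).$$
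Thus $(E+\eta)\beta-B\le E\beta$. ∎

In our applications $w$ is a real function, and we check the hypothesis with the localization identity
$$\operatorname{Re}\langle A_\tau u,w^2u\rangle=Q_\tau(wu)-\big\||\nabla w|u\big\|^2,\qquad|\nabla w|^2=\sum_j\big|[d\pi(X_j),w]\big|^2.\tag{5}$$

## 4. Proof of Theorem B

Fix $\ell\in\Omega$. We use the following standard facts about exponential groups [3].

* The stabilizer $G(\ell)$ is connected.
* The orbit $\Omega$ is locally closed, so it is an embedded copy of $G/G(\ell)$.
* There is a polarization $\mathfrak p\supset\mathfrak g(\ell)$ at $\ell$ satisfying Pukanszky's condition $P\cdot\ell=\ell+\mathfrak p^\perp$, where $P=\exp\mathfrak p$.

### 4.1. A scaling pair

*Some $T_1\in\mathfrak g(\ell)$ acts non-nilpotently on $\mathfrak g/\mathfrak g(\ell)$.*

Suppose not. Let $\mathfrak c$ be a Cartan subalgebra of $\mathfrak g(\ell)$, with Fitting decomposition $\mathfrak g=V_0\oplus V_1$. Then $V_1\subset\mathfrak g(\ell)$, so
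$$V_1=[\mathfrak c,V_1]\subset[\mathfrak g(\ell),\mathfrak g(\ell)]\subset\ker\ell.$$
The subalgebra $\mathfrak k$ generated by $V_1$ lies in $[\mathfrak g(\ell),\mathfrak g(\ell)]$. It is an ideal of $\mathfrak g$, because $[V_0,V_1]\subset V_1$. We have $\mathfrak m=\mathfrak c+[\mathfrak g,\mathfrak g]$, and both summands act nilpotently on $\mathfrak g/\mathfrak k$. By Lie's theorem $\mathfrak m/\mathfrak k$ is nilpotent. So $\ell(\mathfrak m^\infty)=0$, a contradiction.

The form $\ell([\cdot,\cdot])$ puts $\mathfrak p/\mathfrak g(\ell)$ and $\mathfrak g/\mathfrak p$ in $T_1$-invariant duality. Hence $\operatorname{ad}T_1$ has a nonzero eigenvalue on $\mathfrak g/\mathfrak p$. Its real part is nonzero because $G$ is exponential.

Let $(\mathfrak i_j)$ be a composition series of the $\mathfrak g$-module $\mathfrak g$. On each factor the eigenvalues of $\operatorname{ad}T_1$ have a common real part. So $\operatorname{ad}T_1$ has nonzero trace on some factor of the chain of subalgebras $\mathfrak p+\mathfrak i_j$. It follows that one of these subalgebras, $\mathfrak s$, satisfies $\operatorname{tr}\operatorname{ad}_{\mathfrak g/\mathfrak s}T_1\ne0$.

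The characters of $\mathfrak s$ occurring in $\mathfrak g/\mathfrak s$ are restrictions of characters of $\mathfrak g$, by the Lie and Jordan–Hölder theorems. Thus there is a real character $\nu$ of $\mathfrak g$ with
$$\nu|_{\mathfrak s}=\operatorname{tr}\operatorname{ad}_{\mathfrak g/\mathfrak s},\qquad\nu|_{\mathfrak g(\ell)}\ne0.$$

If $\ell|_{\mathfrak g(\ell)}=0$, then $\ell=\operatorname{ad}^*(X)\ell$ for some $X$, so $\mathbb R_+\ell\subset\Omega$. This cannot happen in case (b). If it happens, replace $\ell$ by $\ell+\nu$ and $\Omega$ by $\Omega+\nu$, keeping $\mathfrak g(\ell),\mathfrak p,\mathfrak s,\nu$. In all cases we can now choose
$$T\in\mathfrak g(\ell),\qquad\ell(T)=1,\qquad\nu(T)\ne0.$$

Let $\chi(\exp X)=e^{\nu(X)}$ and, for $R\ge1$, let $\pi=\operatorname{Ind}_P^Ge^{iR\ell}$. Put $S=\exp\mathfrak s$. The space $G/S$ has a measure satisfying
$$\int\phi(g^{-1}y)\,dy=\chi(g)\int\phi(y)\,dy.$$
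By induction in stages, $\pi(g)$ is $\chi(g)^{-1/2}$ times left translation on the $L^2$ sections of a homogeneous Hilbert bundle over $G/S$. Hence $(\pi,\chi)$ is a scaling pair with $\mathcal M=G/S$.

For a section $u$ over $G/P$, the norm $\mathcal N(u)$ depends monotonically on $|u|$ and not otherwise on $R$. It is finite when $u$ is bounded and compactly supported.

### 4.2. The Laplacian

Let $(Y_j)$ be a basis of $\ker\ell$. For $M$ large put
$$L=-T^2-M^2\sum_jY_j^2,\qquad|\xi|^2=\xi(T)^2+M^2\sum_j\xi(Y_j)^2\quad(\xi\in\mathfrak g^*).$$
Then $|\ell|=1$ and $\langle\ell,\nu\rangle=\nu(T)$.

The tangent space of $\Omega$ at $\ell$ is $\mathfrak g(\ell)^\perp$, which annihilates $T$. So for $\xi\in\Omega$ near $\ell$,
$$|\xi(T)-1|\le C\sum_j\xi(Y_j)^2.$$
Hence there is a neighbourhood $\mathcal V$ of $\ell$ such that, for all large $M$,
$$|\xi|>1\qquad(\xi\in\Omega\cap\mathcal V,\ \xi\ne\ell).\tag{6}$$

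For $x=gP$ put
$$\mathcal F_x=g\cdot(\ell+\mathfrak p^\perp),\qquad d(x)=\operatorname{dist}(0,\mathcal F_x),\qquad o=eP.$$
The affine spaces $\mathcal F_x$ are the fibres of $\Omega\cong G/G(\ell)\to G/P$. The point of $\mathcal F_x$ nearest to $0$ depends continuously on $x$. It equals $\ell$ at $x=o$, since $T\in\mathfrak p$, and differs from $\ell$ for $x\ne o$. By (6),
$$d(o)=1,\qquad d>1\text{ on a punctured neighbourhood of }o.\tag{7}$$

In case (b), we claim that for $M$ large we also have
$$\inf_{x\notin B}d(x)>1\quad\text{for every neighbourhood }B\text{ of }o.\tag{8}$$

If $t\ell\in\overline\Omega$, then $t\overline\Omega\subset\overline\Omega$. For $|t|<1$ this gives $0\in\overline\Omega$, which is excluded. For $t=-1$ it makes both $\Omega$ and $-\Omega$ open and dense in $\overline\Omega$, so they coincide. Then some $\operatorname{Ad}(g)$ has the eigenvalue $-1$, which is impossible in an exponential group. Thus the segment $[-\ell,\ell]$ meets $\overline\Omega$ only at $\ell$.

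Take $\mathcal V$ open and so small that $\overline\Omega\cap\mathcal V=\Omega\cap\mathcal V$. As $M\to\infty$, the ellipsoids $\{|\xi|\le1\}$ decrease to $[-\ell,\ell]$. By compactness and (6), for large $M$ we get $|\xi|>1$ on all of $\overline\Omega\setminus\{\ell\}$. Consequently, if $\xi_n\in\mathcal F_{x_n}$ and $|\xi_n|\to1$, then $\xi_n\to\ell$ and $x_n\to o$. This proves (8).

Fix such an $M$.

### 4.3. Two estimates for the quadratic form

Realize $\pi$ by left translations on functions satisfying
$$u(gp)=e^{-iR\ell(\log p)}\Delta(p)u(g),$$
where $\Delta$ is the usual positive normalizing character. For smooth $u$ and $Y\in\operatorname{Ad}(g)\mathfrak p$,
$$d\pi_\tau(Y)u(g)=\big(iR(g\cdot\ell)(Y)+i\tau\nu(Y)+\text{a real number}\big)u(g).$$
The norm of $g\cdot\ell$ restricted to $\operatorname{Ad}(g)\mathfrak p$ is $d(gP)$. At each point choose a unit vector $Y$ attaining this norm and apply Cauchy–Schwarz. Integrating gives
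$$Q_\tau(u)\ge\int_{G/P}\big(Rd(x)-|\tau||\nu|\big)_+^2\,|u|^2.\tag{9}$$

For an upper bound, use coordinates $z\mapsto\exp(z)P$ near $o$, where $z$ lies in a complement of $\mathfrak p$ of dimension $r$. Write
$$u(\exp z)=e^{-iR\ell(z)}J(z)v(z),$$
with $J>0$ chosen so that $\|u\|=\|v\|_{L^2(dz)}$. On $v$, the operator $d\pi(X)$ acts as $V_X+iRb_X(z)$. Here $V_X$ is a real first-order operator and $b_X$ is a smooth real function, both independent of $R$. Checking separately on $\mathfrak p$ and on its complement gives $b_X(0)=\ell(X)$.

Let $u_R$ correspond to $v_R(z)=R^{r/4}v_1(\sqrt Rz)$, where $v_1$ is a real even bump function of norm $1$. Then $\|V_Xv_R\|^2=O(R)$. By evenness, $\int bv_R^2=b(0)+O(1/R)$ for every smooth $b$. Since $v_R$ is real,
$$\|d\pi_\tau(X)u_R\|^2=\|V_Xv_R\|^2+\int(Rb_X+\tau\nu(X))^2v_R^2.$$
Summing over our basis, we obtain
$$Q_\tau(u_R)\le R^2+2R\tau\nu(T)+C(R+\tau^2),\qquad\mathcal N(u_R)\le CR^{r/4}.\tag{10}$$
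Since $\nu(T)\ne0$, we can fix $\tau_1$, independent of $R$, so that for large $R$
$$Q_{\tau_1}(u_R)\le R^2-4R.\tag{11}$$

### 4.4. Proof of (a)

By (7), choose coordinate balls $o\in B_1\Subset B_2\Subset B_3$ and $c>0$ with $d\ge1$ on $B_3$ and $d\ge1+c$ on $\mathcal A=\overline{B_2}\setminus B_1$. Take real cutoffs $\phi\in C_c^\infty(B_2)$ and $\zeta\in C_c^\infty(B_3)$, equal to $1$ on $B_1$ and $B_2$ respectively. The weight $w=\zeta e^{\varepsilon R\phi}$ satisfies
$$|\nabla w|^2\le C\varepsilon^2R^2w^21_{\mathcal A}+C.$$

Let $I=\{\tau\in\mathbb R:|\tau||\nu|\le\frac12\}$. For $\tau\in I$, the potential in (9) is at least $R^2-R+cR^21_{\mathcal A}$ on $B_3$. For a small fixed $\varepsilon>0$, (5) therefore gives
$$\operatorname{Re}\langle A_\tau u,w^2u\rangle\ge(R^2-R)\|wu\|^2-C\|u\|^2.$$
For large $R$ we have $wu_R=e^{\varepsilon R}u_R$. Lemma 6 yields
$$\|1_{[0,R^2-2R]}(A_\tau)u_R\|^2\le Ce^{-2\varepsilon R}\qquad(\tau\in I).$$

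Let $F_R(\lambda)=\Theta((\lambda-R^2)/R)$, where $0\le\Theta\le1$ is smooth, equals $1$ on $(-\infty,-3]$, and vanishes on $[-2,\infty)$. Put $\Phi(\tau)=\langle F_R(A_\tau)u_R,u_R\rangle$. Then $|\Phi|\le Ce^{-2\varepsilon R}$ on $I$. On the other hand, (11) and Chebyshev's inequality give
$$\Phi(\tau_1)\ge1-\frac{R^2-4R}{R^2-3R}\ge\frac1R.$$

If $F_R(L)$ is bounded on $L^p$, then Lemma 5 and (4) give, for a fixed $\theta\in(0,1)$,
$$R^{-1}\le(Ce^{-2\varepsilon R})^\theta\big(CR^{r/2}\|F_R(L)\|_{p\to p}\big)^{1-\theta}.$$
So $\|F_R(L)\|_{p\to p}\ge e^{c'R}$ for large $R$, whereas $\|F_R\|_{(k)}=O(R^{2k})$ for every $k$. Thus $L$ has no differentiable $L^p$ calculus. By the closed graph theorem, some Schwartz function is not an $L^p$ multiplier. ∎

### 4.5. Proof of (b)

Let $E(\tau)=\inf\operatorname{spec}A_\tau$, for $\tau$ between $0$ and $\tau_1$. By (8) and (9), there is $c>0$ such that for large $R$
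$$Q_\tau(u)+(1+c)R^2\|1_{B_1}u\|^2\ge(1+c)R^2\|u\|^2.$$
The operator $A_\tau$ is elliptic on $G/P$, so $1_{B_1}$ is form-compact by Rellich's theorem. Hence the essential spectrum lies in $[(1+c)R^2,\infty)$.

By (10), $E(\tau)\le R^2+O(R)$. Fix $R$ so large that $E(\tau)$ is an isolated eigenvalue of finite multiplicity for all these $\tau$. By (9) and (11),
$$E(0)\ge R^2>E(\tau_1).$$

The operators $A_\tau$ form a self-adjoint holomorphic family of type (B). By analytic perturbation theory [12, Ch. VII], $E$ is continuous, and both $E$ and its eigenprojection $\Pi_\tau$ are analytic outside a finite set. So there is an interval $I$ about a point $\tau_0$ such that:

* $E$ and $\Pi_\tau$ are analytic on $I$, and $E'(\tau_0)\ne0$;
* for $\tau\in I$, the rest of the spectrum lies above $E(\tau)+\gamma$, with $\gamma>0$ fixed.

Choose a compactly supported smooth section $u$ such that $a(\tau)=\langle\Pi_\tau u,u\rangle$ is nonzero at $\tau_0$. Choose a disc $\mathcal D$ about $\tau_0$, inside the strip of Lemma 5, on which $E$ is bounded and injective and $a$ is holomorphic and nonzero. Shrink $I$ to lie in $\mathcal D$.

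Now let $F\in C_0[0,\infty)$ with $F(L)$ bounded on $L^p$, and put
$$\Phi_n(\tau)=e^{nE(\tau)}\langle F(A_\tau)e^{-nA_\tau}u,u\rangle.$$
The heat semigroup is contractive on $L^p$. By Lemma 5, $\Phi_n$ extends holomorphically to $\mathcal D$, with $|\Phi_n|\le C_Fe^{bn}$, where $b=\sup_{\mathcal D}|E|$. On $I$, the spectral theorem gives
$$|\Phi_n(\tau)-F(E(\tau))a(\tau)|\le C_Fe^{-\gamma n}.$$

Apply (4) to $\Phi_{n+1}-\Phi_n$. It shows that $\Phi_n$ converges uniformly on a smaller disc $\mathcal D'$ about $\tau_0$, and $\mathcal D'$ does not depend on $F$. Thus $(F\circ E)a$ extends holomorphically to $\mathcal D'$. Hence $F$ extends holomorphically to $E(\mathcal D')$. ∎

## 5. Proof of Theorem C

### 5.1. Symmetry

The group is exponential, and $[\mathfrak g,\mathfrak g]=\operatorname{span}(X,Y,Z)$. The ideal $\mathfrak n=\operatorname{span}(W,X,Y,Z)$ is nilpotent. We check that there is no Boidol orbit.

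If $\ell$ vanishes on $[\mathfrak g,\mathfrak g]$, it vanishes on $\mathfrak m^\infty$. Otherwise, let $tT+U\in\mathfrak g(\ell)$ with $U\in\mathfrak n$. If $\ell(Z)\ne0$, bracketing with $W$ gives $t=0$. If $\ell(Z)=0$, bracketing with $X$ and $Y$ gives $t\ell(X)=t\ell(Y)=0$, so again $t=0$. Thus $\mathfrak m\subset\mathfrak n$ and $\mathfrak m^\infty=0$.

By Poguntke's theorem, $L^1(G)$ is symmetric.

### 5.2. Representations

For small $\lambda>0$, represent $G$ on $L^2(\mathbb R^2,da\,dx)$ by
$$T\mapsto\partial_a+x\partial_x+\tfrac12,\quad W\mapsto i\lambda a,\quad X\mapsto i\lambda x,\quad Y\mapsto-\partial_x,\quad Z\mapsto i\lambda.$$
Thus $\pi(\exp tT)u(a,x)=e^{t/2}u(a+t,e^tx)$, while $\exp\mathfrak n$ acts by translations and modulations. Let $\chi(\exp tT)=e^{-t}$ and $\chi=1$ on $\exp\mathfrak n$. Then $(\pi,\chi)$ is a scaling pair.

After a Fourier transform in $a$, with dual variable $s$,
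$$Q_\tau(u)=\lambda^2\|u\|^2+\lambda^2\|\partial_su\|^2+\int q_{s-\tau}(u(s,\cdot))\,ds,\tag{12}$$
where
$$q_s(v)=\|xv'+(\tfrac12+is)v\|^2+\|v'\|^2+\lambda^2\|xv\|^2.$$
The forms $q_s$ come from the subgroup generated by $T,X,Y$, which is the Christ–Müller group [4].

Put $\omega(x)=\frac12\log(1+x^2)$. Expanding the squares gives
$$q_s(e^{-is\omega}g)=q_0(g)+s^2\int\frac{|g|^2}{1+x^2}\,dx.\tag{13}$$
Substitute $x=\sinh y$ and $f=(\cosh y)^{1/2}g$. The right side of (13) becomes the form of
$$-\partial_y^2+V_s,\qquad V_s(y)=(s^2+\tfrac14)\operatorname{sech}^2y+\lambda^2\sinh^2y.$$
Let $E(s)>0$ be its lowest eigenvalue, which increases with $|s|$. Put $\Lambda=\log(1/\lambda)$.

**Lemma 7.** *For small $\lambda$, we have $E(2)\le C\Lambda^{-2}$ and $\gamma:=E(2)-E(1)\ge c\Lambda^{-3}$.*

*Proof.* A rescaled bump function supported in $[\Lambda/3,2\Lambda/3]$ gives the first bound.

Let $f$ be the positive, even, normalized ground state for $s=2$. Then $f'(0)=0$ and $f''\le V_2f$. For $0\le t\le y\le\Lambda$,
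$$\frac{(y-t)(1+t)}{1+y}\le\min(1+t,\Lambda-t).$$
So on $[0,\Lambda]$ the function $h(y)=f(y)/(1+y)$ satisfies
$$h(y)\le f(0)+\int_0^y\min(1+t,\Lambda-t)V_2(t)h(t)\,dt.$$
Since $V_2(t)\le Ce^{-2t}+e^{2(t-\Lambda)}$, Gronwall's inequality gives $f(y)\le C(1+y)f(0)$, uniformly in $\lambda$.

For $|y|\ge\Lambda$ we have $V_2\ge1/5$. Hence $\int_{|y|\ge\Lambda}f^2\le5E(2)\le\frac12$, and therefore $f(0)^2\ge c\Lambda^{-3}$. On $[0,1]$ we have $V_2>E(2)$, so $f$ is convex and $f\ge f(0)$ there. Using $f$ as a trial function for $s=1$,
$$E(1)\le E(2)-3\int f^2\operatorname{sech}^2y\,dy\le E(2)-c\Lambda^{-3}.\qquad∎$$

### 5.3. Multipliers of large norm

Let $g$ be the normalized minimizer of the right side of (13) for $s=1$. Then $\|g'\|\le1$ and $\|xg\|\le1/\lambda$. Fix $\psi\in C_c^\infty(-1,1)$ of norm $1$, and set
$$u(s,x)=\psi(s)e^{-is\omega(x)}g(x).$$
Since $\omega^2\le C|x|$, we have $\lambda^2\|\partial_su\|^2\le C\lambda$. In the original variables, $u=\check\psi(a-\omega(x))g(x)$, so $\|u\|_q=\|\check\psi\|_q\|g\|_q$. Together with (12) and (13), this gives
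$$Q_0(u)\le E(1)+C\lambda,\qquad\mathcal N(u)\le C/\lambda.\tag{14}$$

Put
$$\kappa=\frac{\sqrt\gamma}{2\lambda},\qquad w(s)=\sinh\big(\kappa\min(1,(2-|s|)_+)\big).$$
Then $|\nabla w|^2=\lambda^2|w'|^2\le\frac\gamma4(1+w^2)$. For $\tau\in[4,5]$ we have $|s-\tau|\ge2$ on the support of $w$. By (5) and (12),
$$\operatorname{Re}\langle A_\tau v,w^2v\rangle\ge\big(E(2)-\tfrac\gamma4\big)\|wv\|^2-\tfrac\gamma4\|v\|^2.$$
Since $wu=(\sinh\kappa)u$, Lemma 6 yields
$$\|1_{[0,E(1)+\gamma/2]}(A_\tau)u\|\le1/\sinh\kappa\qquad(4\le\tau\le5).\tag{15}$$

Fix $1<\sigma'<\sigma$. Take $0\le\Theta\le1$ of Gevrey class $\sigma'$, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. Let
$$F_\lambda(t)=\Theta\big((t-E(1))/\gamma\big),\qquad\Phi(\tau)=\langle F_\lambda(A_\tau)u,u\rangle.$$
By (15), $|\Phi|\le(\sinh\kappa)^{-2}$ on $[4,5]$. By (14) and Chebyshev's inequality, $\Phi(0)\ge\gamma/8$ for small $\lambda$. Lemma 5 and (4) give, with $\theta\in(0,1)$ depending only on $p$,
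$$\gamma/8\le(\sinh\kappa)^{-2\theta}\big(C\lambda^{-2}\|F_\lambda(L)\|_{p\to p}\big)^{1-\theta}.$$
Since $\kappa\ge c\Lambda^{-3/2}e^\Lambda$, we conclude that, for small $\lambda$,
$$\|F_\lambda(L)\|_{p\to p}\ge\exp(e^{\Lambda/2}).\tag{16}$$

Let $\mathcal G$ be the Banach space of smooth functions on $[0,\infty)$ that vanish on $[1,\infty)$ and have finite norm $\sup_j\|F^{(j)}\|_\infty/(j!)^\sigma$. By Lemma 7,
$$\|F_\lambda\|_{\mathcal G}\le C\sup_j\,(C/\gamma)^j(j!)^{\sigma'-\sigma}\le\exp\big(C\Lambda^{3/(\sigma-\sigma')}\big).$$
If every $F\in\mathcal G$ were an $L^p$ multiplier, the closed graph theorem would give $\|F(L)\|_{p\to p}\le C\|F\|_{\mathcal G}$. This contradicts (16). ∎

## 6. Proofs of the corollaries

**Corollary 1.** A closed Boidol orbit does not contain $0$, so Theorem B(b) proves the "if" part.

Now let $\mathfrak g$ consist of the real traceless upper triangular $n\times n$ matrices, with $n\ge4$. A suitable diagonal one-parameter group contracts $[\mathfrak g,\mathfrak g]$. So the closure of every coadjoint orbit contains a character of $\mathfrak g$. The closed orbits are therefore single characters, and these are not Boidol orbits.

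Take $\ell(A)=A_{13}+A_{44}$. The matrix $\operatorname{diag}(1,-2,1,0,\dots,0)$ lies in $\mathfrak g(\ell)$ and acts on $E_{12},E_{23}$ with eigenvalues $3,-3$. Hence $\mathfrak m^\infty$ contains $E_{12}$, $E_{23}$ and their bracket $E_{13}$. So the orbit $\Omega$ of $\ell$ is a Boidol orbit.

Conjugation by $G$ preserves the upper left $3\times3$ block and the diagonal of $U=\operatorname{diag}(1,1,1,-3,0,\dots,0)$. Thus $\xi(U)=-3$ for all $\xi\in\Omega$, and $0\notin\overline\Omega$. Theorem B(b) applies. ∎

**Corollary 2.** The Boidol orbits of $G\times\mathbb R$ are the sets $\Omega\times\{t\}$, where $\Omega$ is a Boidol orbit of $G$. If there are none, $L^1(G\times\mathbb R)$ is symmetric, which excludes holomorphic type. Otherwise, apply Theorem B(b) to $\Omega\times\{1\}$. ∎

**Corollary 3.** Theorem A gives $2\Rightarrow3$, and $3\Rightarrow4$ is trivial. Theorem B(a) and Poguntke's theorem give $4\Rightarrow1$.

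For $1\Rightarrow2$, suppose that $(*)$ fails for $\alpha,\beta$. By hypothesis they are linearly independent. Choose $T\in\mathfrak h$ with $\alpha(T)=1$ and $\beta(T)=-1$. On $\mathfrak g_{\alpha+\beta}$, the operator $\operatorname{ad}T$ is semisimple with purely imaginary eigenvalues. It vanishes there because $G$ is exponential.

Choose $\ell$ vanishing on all other weight spaces, with $\ell([\mathfrak g_\alpha,\mathfrak g_\beta])\ne0$. Then $T\in\mathfrak g(\ell)$. Since $\operatorname{ad}T$ is invertible on $\mathfrak g_\alpha$ and $\mathfrak g_\beta$, both spaces and their bracket lie in $\mathfrak m^\infty$. So $\ell$ lies on a Boidol orbit, and $L^1(G)$ is not symmetric. ∎
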